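\documentclass[11pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{parskip}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The Willmore cost of regular homotopies in positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the least Willmore energy needed to deform a closed surface in $\R^3$, through immersions, into a reparametrisation of itself.
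The surface is the Clifford torus in genus one, and a pair of spheres joined by $g+1$ necks in genus $g\geq2$.
For every mapping class that can be realised at all, we prove the following alternative.
If the number of quadruple points of a generic realising homotopy is odd, the min-max energy is exactly $16\pi$.
If it is even, the min-max energy is at most $12\pi$.
Neither constant depends on the genus or on the complexity of the mapping class.
In particular, the eversion of the Clifford torus that exchanges meridians and parallels costs exactly $16\pi$, while in every positive genus there is an eversion that is cheaper than any eversion of the sphere.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Smale proved that the sphere can be turned inside out through immersions \cite{Smale}, and Kusner proposed to measure such deformations by the largest value that they give to the Willmore energy
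\[
    W(f)=\int_\Sigma H^2\,d\mu ,\qquad H=\tfrac12(\kappa_1+\kappa_2);
\]
see \cite{FSK,Riviere}.
Li and Yau showed that an immersion of a closed surface with a $k$-fold point has $W\geq4\pi k$ \cite{LiYau}.
Every sphere eversion has a quadruple point \cite{MaxBanchoff} and so costs at least $16\pi$, a value which Kusner conjectured to be sharp.
Rivi\`ere developed a min-max theory for Willmore spheres and asked for its extension to general surfaces \cite[Open Problem 3]{Riviere}.
For spheres, the components of the sublevel sets of $W$ are described up to $8\pi$ by the work of Kuwert and Sch\"atzle \cite{KS}, and up to $12\pi$ by M\"ader-Baumdicker and Seidel \cite{MBS}.

In this article we treat the min-max problem for surfaces of arbitrary positive genus, where to our knowledge no upper bound was available.
Two difficulties arise that are absent for the sphere.
There are infinitely many mapping classes to realise, and we want one bound for all of them.
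Moreover the handles cannot be carried along as small connected summands, since by the theorem of Marques and Neves \cite{MN} such a summand adds at least $2\pi^2-4\pi$ to the energy.

Let $\Sigma$ be the closed oriented surface of genus $g\geq1$ and let $f:\Sigma\to\R^3$ be an embedding.
Denote by $\Gamma=\Gamma(f)$ the group of isotopy classes of diffeomorphisms $h$ of $\Sigma$, of either orientation, such that $f\circ h$ is regularly homotopic to $f$.
The \emph{cost} of $h\in\Gamma$ is
\[
    \beta(f,h):=\inf\Big\{\max_{0\leq t\leq1}W(f_t)\ :\ f_t\text{ is a regular homotopy from }f\text{ to }f\circ h\Big\}.
\]
If $h$ reverses orientation, these homotopies are eversions.
Put $e(h)=1$ in that case and $e(h)=0$ otherwise.
With $h_*$ the map induced on $H_1(\Sigma;\Z_2)$, define the \emph{parity}
\[
    \Psi(h):=\rank(h_*-\mathrm{Id})+(g+1)e(h)\pmod 2 .
\]
We shall use the following theorem of Nowik \cite{Nowik}.

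\begin{theorem}[Quadruple point formula]\label{T:nowik}
For $h\in\Gamma$, the number of quadruple points of any generic regular homotopy from $f$ to $f\circ h$ is congruent to $\Psi(h)$ modulo $2$.
In particular $\Psi:\Gamma\to\Z_2$ is a homomorphism.
\end{theorem}

Together with the Li--Yau inequality this gives
\begin{equation}\label{E:lower}
    \beta(f,h)\geq16\pi\qquad\text{whenever }\Psi(h)=1 .
\end{equation}

Our upper bounds come from deformations of a single handle.
The most expensive of them turns a catenoid inside out.
Let $C=\{x_1^2+x_2^2=\cosh^2x_3\}$.
We write $C^+$ for $C$ oriented by the normal pointing towards the axis, and $C^-$ for the opposite orientation.
Let $C^\pm_\ell$ be the result of flattening both ends at a large radius $\ell$, as described in Section \ref{S:prelim}.

\begin{theorem}[Reversal of the catenoid]\label{T:reversal}
For every $\eps>0$ and all sufficiently large $\ell$, the surfaces $C^+_\ell$ and $C^-_\ell$ are joined by a path of immersed cylinders with flat ends along which $W<8\pi+\eps$.
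\end{theorem}

\subsection{Results for closed surfaces}

Let $f_1$ be the Clifford torus,
\[
    f_1(\theta,\phi)=\big((\sqrt2+\cos\phi)\cos\theta,\ (\sqrt2+\cos\phi)\sin\theta,\ \sin\phi\big).
\]
For $g\geq2$ let $f_g$ be an embedding with $W(f_g)<9\pi$ that consists of two nearly coincident spheres joined by $g+1$ small catenoidal necks along the equator.
Surfaces of this kind are the classical comparison surfaces for the Willmore problem \cite{KP,Kusner,Wojtowytsch}; we fix one in Section \ref{S:main}.
Our main result is the following.

\begin{theorem}[Cost of a regular homotopy]\label{T:main}
Let $g\geq1$ and $h\in\Gamma(f_g)$. Then
\[
    \beta(f_g,h)=16\pi\quad\text{if }\Psi(h)=1,
    \qquad\qquad
    \beta(f_g,h)\leq12\pi\quad\text{if }\Psi(h)=0 .
\]
Consequently the embeddings $f_g\circ h$, $h\in\Gamma(f_g)$, lie in exactly two components of $\{W<E\}$ if $12\pi<E\leq16\pi$, and in a single component if $E>16\pi$.
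\end{theorem}

By Waldhausen's theorem \cite{Waldhausen}, every unknotted embedding of $\Sigma$ is isotopic to a reparametrisation of $f_g$.
Up to isotopy of the endpoints, Theorem \ref{T:main} therefore covers every regularly homotopic pair of unknotted embeddings.

\begin{corollary}[Eversions]\label{C:eversions}
\leavevmode
\begin{enumerate}
\item The eversion of the Clifford torus given by $h(\theta,\phi)=(\phi,\theta)$ costs exactly $16\pi$.
\item The cost of deforming $f_g$ into its composition with a reflection of $\R^3$ is exactly $16\pi$ if $g$ is even, and at most $12\pi$ if $g$ is odd.
\item For every $g\geq1$, some eversion of $f_g$ costs at most $12\pi$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not determine the exact cost when $\Psi(h)=0$.
By the Li--Yau inequality it is at least $8\pi$ unless $f_g\circ h$ is isotopic to $f_g$.
We also make no claim that the infimum defining $\beta$ is attained.
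\end{remark}

The proof runs as follows.
Removing one neck from $f_g$ leaves a surface $X$ of genus $g-1$ whose energy can be made close to $8\pi$.
The missing handle may be restored as a catenoid at a double point of $X$, at almost no cost.
It may also be restored as a round sphere joined to $X$ by two necks, at a cost of $4\pi$.
In the second form the feet of the handle move freely over $X$, and a passage through the Clifford torus exchanges its meridian with a dual curve.
Using Hirose's generators for the spin mapping class group \cite{Hirose}, we show that the motions of this one handle and of its dual generate all orientation preserving classes of even parity.
Applying the exchange to each neck in turn gives an eversion.
All of this takes place at the level $8\pi+4\pi$.
Finally, Theorem \ref{T:reversal} supplies a class of odd parity at the level $8\pi+8\pi$.

\section{Preliminaries}\label{S:prelim}

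All surfaces are oriented, and all M\"obius transformations preserve the orientation of $\R^3\cup\{\infty\}$.
The integral $\E(f)=\int(H^2-K)\,d\mu$ is invariant under conformal changes of the ambient metric.
For closed surfaces $W=\E+2\pi\chi$, and we use this to define $W$ for surfaces passing through $\infty$.

Paths of immersions are continuous in $W^{2,4}$, which allows surfaces that are $C^1$ and piecewise smooth.
An \emph{$E$-path} is a path along which $W<E$.
The set $\{W<E\}$ is open in $W^{2,4}$, so an $E$-path between smooth embeddings can be replaced by a smooth generic one.
We often describe a path by cutting and pasting, without naming a parametrisation.
The domains then form a bundle over an interval, and any parametrisation of the first surface extends along the path.

For an immersion $f$ of $\Sigma$ set
\[
    G_E(f):=\{h\ :\ f\text{ and }f\circ h\text{ are joined by an }E\text{-path}\}.
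\]
If $W(f)<E$, this is a group of mapping classes, and it does not change when $f$ moves along an $E$-path.

An immersion $f$ determines a function $q:H_1(\Sigma;\Z_2)\to\Z_2$ with
\[
    q(x+y)=q(x)+q(y)+x\cdot y .
\]
On a simple closed curve, $q$ counts modulo $2$ the full twists of the image of an annular neighbourhood.
Two immersions are regularly homotopic precisely when they have the same $q$, and embeddings have Arf invariant zero \cite{Pinkall}.
Thus $\Gamma$ is the stabiliser of $q$.
We write $\Gamma^+$ for its orientation preserving subgroup.

A nonseparating simple closed curve $a$ is \emph{untwisted} if $q(a)=0$.
Two untwisted curves are \emph{dual} if they cross exactly once.
Curves are unoriented and are taken up to isotopy.
If $a$ is untwisted, the Dehn twist $T_a$ satisfies $T_a\notin\Gamma$ and $T_a^2\in\Gamma$.
Let $\Sigma_a$ be the closed surface obtained by cutting along $a$ and capping off with two discs, and set
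\[
    K_a:=\{h\in\Gamma^+\ :\ h(a)=a\text{ and }h\text{ induces the trivial mapping class of }\Sigma_a\}.
\]

\subsection{On ends and their flattening}

An end of an immersed surface is \emph{regular} if it has a parametrisation $F(\zeta)$, defined for large $\zeta\in\R^2$, such that
\begin{equation}\label{E:end}
    |D^j(F(\zeta)-A\zeta)|\leq c|\zeta|^{\frac12-j},\qquad j=0,1,2,
\end{equation}
with $A:\R^2\to\R^3$ linear and injective.
It is \emph{flat} if $F(\zeta)=A\zeta$ for large $\zeta$.
Along paths these conditions are required to hold uniformly.
For a surface $N$ of finite topology whose $k$ ends are regular, the Gauss--Bonnet theorem gives
\begin{equation}\label{E:GB}
    W(N)=\E(N)+2\pi(\chi(N)-k).
\end{equation}
Call a point of a closed surface \emph{simple} if the immersion is smooth near it and no other point has the same image.
Sending a simple point to $\infty$ by a M\"obius transformation produces one regular end and, by \eqref{E:GB}, lowers $W$ by $4\pi$.

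Fix a smooth function $\eta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
To \emph{flatten} a regular end at radius $\ell$ is to replace $F$ by
\[
    A\zeta+\eta(|\zeta|/\ell)\,(F(\zeta)-A\zeta).
\]
On $\{|\zeta|\geq\ell\}$ both maps have first derivative $A+O(|\zeta|^{-1/2})$ and second derivative $O(|\zeta|^{-3/2})$.
For large $\ell$ the new end is therefore immersed, and $W$ changes by $O(\ell^{-1})$.
The surfaces $C^\pm_\ell$ are obtained in this way from the graphs $x_3=\pm\operatorname{arcosh}|\zeta|$.

\section{Insertion of necks}\label{S:necks}

Let $X:M\to\R^3$ be an immersion of a closed, possibly disconnected, surface.
Suppose that $X(p_1)=X(p_2)$ with $p_1\neq p_2$, and that $X$ is smooth near these points.
Let $N$ be a surface with two flat ends.
We shall insert $N$ at the double point, whatever the angle between the two sheets.

\emph{Gluing data} consist of a M\"obius transformation $\Phi$ with $\Phi(0)=X(p_1)$ and two smooth paths $n_1,n_2:[0,1]\to S^2$, constant near their endpoints.
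The path $n_i$ runs from the normal of the $i$-th end of $N$ to the normal of $\Phi^{-1}\circ X$ at $p_i$.
Given a small $\delta>0$, we work in the chart $\Phi$ and proceed in three steps.
\begin{enumerate}
\item Write the sheet through $p_i$ as the graph of a function $w_i(y)=O(|y|^2)$ over its tangent plane, and replace $w_i$ by $(1-\eta(|y|/\delta))w_i$.
\item Choose $\Lambda$ so that outside $B_\Lambda$ the surface $N$ consists only of its two planar ends.
Choose $\rho>0$ with $\rho\Lambda e^{1/\delta}<\delta$.
Remove the disc of radius $\rho\Lambda e^{1/\delta}$ from each of the two sheets, and add $\rho(N\cap B_\Lambda)$.
\item Join the $i$-th end to the $i$-th sheet by the annulus swept out by the circles
\[
    \{y\ :\ |y|=\rho\Lambda e^{\tau},\ y\cdot n_i(\delta\tau)=0\},\qquad0\leq\tau\leq1/\delta .
\]
\end{enumerate}
The result is an oriented immersed surface, denoted $X\#N$.

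\begin{lemma}\label{L:insert}
We have $W(X\#N)=W(X)+W(N)+O(\delta)$.
The error is independent of $\rho$, and is uniform over compact families of $X$ and of gluing data.
\end{lemma}

\begin{proof}
The first step keeps second derivatives bounded and alters a region of area $O(\delta^2)$.
The annuli of the third step can be parametrised as
\begin{equation}\label{E:twist}
    (\tau,\theta)\longmapsto\rho\Lambda e^\tau R(\delta\tau)(\cos\theta,\sin\theta,0),
\end{equation}
where $R$ is a path in $SO(3)$ with $Re_3=n_i$.
Over a $\tau$-interval of unit length this map is, after a rotation and a dilation, within $O(\delta)$ of a planar annulus in $C^2$.
Each of the $O(1/\delta)$ intervals therefore contributes $O(\delta^2)$ to $\E$.
Hence $\E(X\#N)=\E(X)+\E(N)+O(\delta)$.
Now use \eqref{E:GB} and $\chi(X\#N)=\chi(M)+\chi(N)-2$.
\end{proof}

A \emph{node} of $X$ is a pair $\{p_1,p_2\}$ as above together with a sign $\sigma$.
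A \emph{nodal immersion} is an immersion with finitely many disjoint nodes.
A \emph{resolution} is obtained by inserting $C^\sigma_\ell$ at each node, with gluing data and parameters $\delta,\ell,\rho$ that may depend on the node.
The order of $p_1,p_2$ does not matter, because a half-turn about a horizontal axis preserves $C^\sigma_\ell$ and exchanges its ends.
M\"obius transformations carry resolutions to resolutions.
Reversing the orientation changes the sign of every node.
The construction is local, so it also applies to surfaces with ends.

A resolution is \emph{$E$-admissible} if its energy is less than $E$, and remains so when any of the parameters $\delta$ and $1/\ell$ are decreased.
If $W(X)<E$, then by Lemma \ref{L:insert} this holds, for given gluing data, once those parameters are small.

\begin{proposition}\label{P:lift}
Let $X_t$, $0\leq t\leq1$, be an $E$-path of nodal immersions, smooth near the nodes.
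Then any $E$-admissible resolutions of $X_0$ and $X_1$ are joined by an $E$-path consisting of resolutions of the $X_t$.
\end{proposition}

\begin{proof}
The M\"obius transformations fixing a point form a connected group, and $S^2$ is simply connected.
The gluing data given at $t=0$ and $t=1$ therefore extend to all $t$.
By Lemma \ref{L:insert}, sufficiently small parameters give an $E$-path of resolutions.
At each end we join it to the given resolution by varying the parameters, which admissibility permits.
\end{proof}

\begin{lemma}\label{L:belt}
Let $f$ parametrise a resolution with $W(f)<E$, and let $a$ be the waist of one of its necks.
Then $q(a)=0$ and $T_a^2\in G_E(f)$.
\end{lemma}

\begin{proof}
In the chart $\Phi$, the curve $a$ is isotopic to the core of a round planar annulus, so $q(a)=0$.
Decreasing $\rho$ makes the modulus of this annulus as large as we wish and does not change the energy.
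On the annulus, $f\circ T_a^2$ has the form \eqref{E:twist}, with $R$ a loop of rotations through the total angle $4\pi$ about the normal.
This loop is contractible in $SO(3)$.
A contraction gives a regular homotopy to $f$.
By the estimate in Lemma \ref{L:insert}, its additional energy tends to zero as the modulus tends to infinity.
\end{proof}

\section{Proof of the Reversal Theorem}\label{S:reversal}

We use the spinor representation of surfaces \cite{Konopelchenko,Taimanov}.
For $\psi=(u,v)$ and $\psi'=(u',v')$ in $\CC^2$, put
\[
    J\psi=(\bar v,-\bar u),\qquad
    \Theta(\psi,\psi')=\big(uu'-vv',\ i(uu'+vv'),\ uv'+vu'\big).
\]
The vector $\Theta(\psi,J\psi)$ is real and has length $|\psi|^2$.
Suppose that $V$ is a real function of $z=re^{i\theta}$ and that
\begin{equation}\label{E:dirac}
    \db\psi=VJ\psi .
\end{equation}
Then $\db\Theta(\psi,\psi)=2V\Theta(\psi,J\psi)$ is real, so the form $\omega_\psi=\re(\Theta(\psi,\psi)\,dz)$ is closed.
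Where $\psi\neq0$, a primitive of $\omega_\psi$ is a conformal immersion with metric $|\psi|^4|dz|^2$, and
\begin{equation}\label{E:density}
    H^2\,d\mu=4V^2\,dx\,dy .
\end{equation}
The solutions of \eqref{E:dirac} form a real vector space on which $SU(2)$ acts.
If $V$ is locally bounded, a nonzero solution on a connected domain has isolated zeros, by the Carleman similarity principle \cite[Section 2.3]{MS}.

In the coordinate $\zeta=1/z$, equation \eqref{E:dirac} holds for $i\zeta^{-1}\psi(1/\zeta)$ with potential $|\zeta|^{-2}V(1/\zeta)$.
It is thus an equation for pairs of sections of the spin bundle of $S^2=\CC\cup\{\infty\}$.
All function spaces below refer to such sections.

The next potential is that of Enneper's surface inverted in its centre; compare \cite{TaimanovEnneper}.
The lemma is verified in the Appendix.

\begin{lemma}\label{L:enneper}
Write $c=\cos2\theta$, $s=\sin2\theta$, $m=1+r^2$ and $d=m^2-r^2c^2$, and set
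\[
    U=\frac{\sqrt3\,mc}{d},\qquad
    \psi_*=\frac1d\Big(r^2(m+c^2-ics),\ \sqrt3\,\bar z\,(c+ism)\Big).
\]
Then $\db\psi_*=UJ\psi_*$, and the positive and negative parts of $U$ satisfy $4\int_\CC U_\pm^2=4\pi$.
Moreover $|D^jU|\leq c_jr^{-j}(1+r^2)^{-1}$.
We have $\psi_*=O(r)$ at $0$ and $\psi_*=(1,0)+O(r^{-1})$ at $\infty$, with the corresponding bounds for derivatives.
\end{lemma}

\begin{lemma}\label{L:invertible}
For $0\leq\kappa\leq1$ the operator $\db-\kappa UJ:W^{1,4/3}\to L^{4/3}$ is invertible.
\end{lemma}

\begin{proof}
The spin bundle of $S^2$ has degree $-1$, so $\db$ is invertible.
Our operator is a compact perturbation of $\db$, and its kernel lies in $W^{1,2}$.
It suffices to show that this kernel is trivial for $0<\kappa\leq1$.

For a real potential $V$ with $mV$ bounded, consider $D_V=m(J^{-1}\db-V)$.
It is self-adjoint for the real inner product $\re\int\langle\psi,\psi'\rangle m^{-1}dx\,dy$ and has compact resolvent.
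By perturbation theory \cite{Kato}, its eigenvalues can be listed as $\cdots\leq\lambda_0(V)\leq\lambda_1(V)\leq\cdots$, continuous and nonincreasing in $V$, with $\lambda_0(0)<0<\lambda_1(0)$.

B\"ar's inequality \cite{Bar} states that $4\int V^2\geq4\pi$ whenever $V$ is a smooth positive potential on $S^2$ for which \eqref{E:dirac} has a nonzero global solution.
It implies
\begin{equation}\label{E:bar}
    \lambda_1(U_+)\geq0 .
\end{equation}
Indeed, otherwise $\lambda_1(\alpha U_+)<0$ for some $\alpha<1$.
Choose a smooth positive potential $V\geq\alpha U_+$ with $4\int V^2<4\pi$.
Then $\lambda_1(tV)=0$ for some $t\in(0,1)$, which contradicts B\"ar's inequality.

Suppose that $D_{\kappa U}$ has a kernel, so that $\lambda_1(\kappa U)\leq0$ or $\lambda_0(\kappa U)\geq0$.
Multiplication by $i$ conjugates $D_V$ to $-D_{-V}$.
The second case is therefore the first with $-U$ in place of $U$, and the same argument handles both.
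In the first case, monotonicity and \eqref{E:bar} give
\[
    0\leq\lambda_1(U_+)\leq\lambda_1(U_+-tU_-)\leq\lambda_1(\kappa U)\leq0,\qquad0\leq t\leq\kappa .
\]
For each such $t$ let $\psi_t$ be a unit vector in the kernel of $D_{U_+-tU_-}$.
Self-adjointness gives $\re\int U_-\langle\psi_t,\psi_{t'}\rangle\,dx\,dy=0$ for $t\neq t'$.
The $\psi_t$ are bounded in $W^{1,2}$.
Along a sequence of distinct values of $t$ they therefore converge in $L^2$ to a nonzero solution $\psi$ of an equation \eqref{E:dirac}, and $\int U_-|\psi|^2=0$.
Then $\psi$ vanishes on an open set, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:reversal}]
We first construct solutions with a pole at each of $0$ and $\infty$.
Let $\mathbf e=(1,0)$, $\xi\in\CC^2$ and $\kappa\in[0,1]$.
A simple pole belongs to $L^{4/3}$.
By Lemma \ref{L:invertible}, equation \eqref{E:dirac} with $V=\kappa U$ therefore has unique solutions $\psi^\infty_\kappa$ on $\CC$ and $\psi^0_{\kappa,\xi}$ on $S^2\setminus\{0\}$ such that
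\[
    \psi^\infty_\kappa-(1-\eta(r))\,\mathbf e\in W^{1,4/3},\qquad
    \psi^0_{\kappa,\xi}-\eta(r)\,\xi/z\in W^{1,4/3}.
\]
They are smooth on $\CC\setminus\{0\}$ and real analytic in $\kappa$.
Since $W^{1,4/3}\subset L^4$, each is of class $W^{1,4}$, and so continuous, away from its pole.
In particular $\gamma(\kappa):=\psi^\infty_\kappa(0)$ is real analytic on $[0,1]$.
By uniqueness $\psi_0^\infty=\mathbf e$ and $\psi^\infty_1=\psi_*$, so
\begin{equation}\label{E:gamma}
    \gamma(0)=\mathbf e,\qquad\gamma(1)=0 .
\end{equation}

Set $\psi=\psi^\infty_\kappa+\psi^0_{\kappa,\xi}$.
The $L^4$ bound on the remainders and interior estimates on dyadic annuli give
\begin{equation}\label{E:asymp}
    D^j(\psi-\xi/z)=O(r^{-\frac12-j})\ \text{ as }r\to0,\qquad
    D^j(\psi-\mathbf e)=O(r^{-\frac12-j})\ \text{ as }r\to\infty,
\end{equation}
uniformly in $\kappa$ and for $|\xi|=1$.

Next we compute the period of $\omega_\psi$ around a circle centred at $0$.
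The term quadratic in $\psi^\infty_\kappa$ has no period, as we see by shrinking the circle to $0$.
Shrinking it to $\infty$ shows the same for the term quadratic in $\psi^0_{\kappa,\xi}$.
Evaluating the mixed term at $0$ leaves
\[
    \oint\omega_\psi=2\re\big(2\pi i\,\Theta(\gamma(\kappa),\xi)\big).
\]
This vanishes whenever $J\gamma(\kappa)\in\R\xi$.

Dividing the analytic function $J\gamma$ by a real polynomial removes its zeros.
We thus find a smooth path of unit vectors $\xi(\kappa)$ with $\xi(0)=J\mathbf e$ and $J\gamma(\kappa)\in\R\xi(\kappa)$.
Now move $(\kappa,\xi)$ in three stages.
Follow $(\kappa,\xi(\kappa))$ from $\kappa=0$ to $\kappa=1$.
Keeping $\kappa=1$, turn $\xi$ from $\xi(1)$ to $-\xi(1)$ in the unit sphere.
Then follow $(\kappa,-\xi(\kappa))$ back to $\kappa=0$.
The period vanishes throughout; in the middle stage this is due to \eqref{E:gamma}.

We obtain a smooth family of solutions $\psi_t$, $0\leq t\leq1$, with potentials $\kappa_tU$ and primitives $F_t:\CC\setminus\{0\}\to\R^3$.
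By \eqref{E:asymp} the two ends of $F_t$ are uniformly regular.
At $t=0,1$ we have $\psi_t=(1,\mp1/z)$, and we may take
\[
    F_t=\big((r+r^{-1})\cos\theta,\ -(r+r^{-1})\sin\theta,\ \mp2\log r\big).
\]
After dilation by $\frac12$ these are parametrisations of $C$ with opposite orientations.
Flatten the ends at a large radius $\ell$.
At $t=0,1$, interpolating between this parametrisation of the ends and the graphical one joins the result to $C^+_\ell$ and $C^-_\ell$.
By \eqref{E:density} and Lemma \ref{L:enneper}, the energy is at most $8\pi+O(\ell^{-1})$ throughout.

It remains to remove the zeros of $\psi_t$.
Apart from the linear maps in \eqref{E:end}, the flattened surfaces depend only on the restriction of $F_t$ to a compact annulus $\Omega$.
The set $Z=\{(t,z):\psi_t(z)=0\}$ is compact, has finite slices, and avoids both $t=0,1$ and the flattening regions.

We claim that for each $(t,z_0)\in Z$ there is a smooth $\phi$, supported outside $\Omega$, such that $(\db-\kappa_tUJ)^{-1}\phi$ does not vanish at $z_0$.
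Otherwise the Green's function of $D_{\kappa_tU}$ with pole $z_0$ would vanish outside $\Omega$, and then everywhere by unique continuation.
Using the action of $SU(2)$ and the compactness of $Z$, we obtain finitely many solutions $\varphi^1_t,\dots,\varphi^n_t$ on $\Omega$, smooth in $t$, whose values span $\CC^2$ over $\R$ at every point of $Z$.
The variables $(t,z)$ have three real dimensions and the target has four.
By Sard's theorem,
\[
    \psi^y_t:=\psi_t+\sum_jy_j\varphi^j_t
\]
has no zeros on $[0,1]\times\Omega$ for almost every small $y\in\R^n$.

The form $\omega_{\psi_t^y}$ has a period $P_t(y)=O(|y|)$, which we now correct.
For each $t$ some ray from $0$ to $\infty$ avoids the zeros of $\psi_t$, and it continues to do so for nearby $t$.
Take closed forms of period $1$ supported near such rays and combine them by a partition of unity in $t$.
This gives closed forms $\vartheta_t$ of period $1$ that vanish on a neighbourhood $O$ of $Z$.
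The form
\[
    \omega_{\psi^y_t}-P_t(y)\,\vartheta_t
\]
is exact, and we use its primitive on $\Omega$ in place of $F_t$.
On $O$ this primitive is an immersion satisfying \eqref{E:density} with $V=\kappa_tU$.
Off $O$ it converges smoothly to the immersion $F_t$ as $y\to0$.
For small generic $y$ the flattened surfaces are therefore immersed and have energy less than $8\pi+\eps$.
At $t=0,1$, where there were no zeros, we let $y$ return to $0$ along a segment.
\end{proof}

\section{Construction and motion of pipes}\label{S:pipes}

In this section $X:M\to\R^3$ is a smooth immersion of a connected closed surface, and
\[
    E>W(X)+4\pi .
\]
We assume that $X$ has a \emph{double disc}: two disjoint discs of $M$ that are mapped onto the same planar disc with opposite normals.
Let $X^\sigma$ denote $X$ with a node of sign $\sigma$ at the centre of the double disc.

Given $x,y\in M$ with $X(x)\neq X(y)$, let $S$ be the round sphere that has the segment from $X(x)$ to $X(y)$ as a diameter.
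Orient $S$ by its inward normal if $\sigma=+$, and by its outward normal if $\sigma=-$.
The \emph{pipe} $P^\sigma(x,y)$ is the nodal immersion $X\sqcup S$ with two nodes of sign $\sigma$, pairing $x$ and $y$ with the endpoints of this diameter.
Its energy is $W(X)+4\pi$.
The pairs with $X(x)=X(y)$ form a closed set that is locally contained in two-dimensional submanifolds of $M\times M$, so generic paths avoid them.
By Proposition \ref{P:lift}, all $E$-admissible resolutions of pipes of one sign are joined by $E$-paths.

A resolution of $X^\sigma$ or of a pipe is $M$ with one handle attached.
When it is parametrised by $\Sigma$, the waist of the handle is an untwisted curve $a$, which we call the \emph{neck curve}.
There is then an identification $\Sigma_a\cong M$, well defined up to isotopy.
A path \emph{respects the handle} if the neck curve and this identification agree, up to isotopy, at its two ends.
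The paths given by Proposition \ref{P:lift} have this property.

\begin{proposition}[Moving the feet]\label{P:feet}
If $f$ parametrises an $E$-admissible resolution of a pipe with neck curve $a$, then $K_a\subset G_E(f)$.
\end{proposition}

\begin{proof}
Let $k\in K_a$.
It induces a mapping class of $(M,\{x,y\})$ that becomes trivial when the two points are forgotten.
By the Birman exact sequence \cite{FM}, this class is produced by a loop of unordered pairs $\{x_t,y_t\}$.
We may assume that $X(x_t)\neq X(y_t)$ for all $t$.
Proposition \ref{P:lift}, applied to the loop $P^\sigma(x_t,y_t)$, gives an element $h\in G_E(f)$ that fixes $a$ and induces the same class.
Hence $k=hT_a^j$ for some $j$.
Both $h$ and $k$ preserve $q$, so $j$ is even, and Lemma \ref{L:belt} finishes the proof.
\end{proof}

The next proof shrinks a sphere into a catenoid, a deformation also used in \cite{MBS}.

\begin{proposition}[From a neck to a pipe]\label{P:transfer}
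Any $E$-admissible resolutions of $X^\sigma$ and of a pipe of sign $\sigma$ are joined by an $E$-path that respects the handle.
\end{proposition}

\begin{proof}
Fix $\eps>0$, small compared with $E-W(X)-4\pi$.
Place the double disc in $\Pi=\{x_3=0\}$ with centre $0$.
Call \emph{first} the sheet whose normal agrees with that of the lower end of $C^\sigma$.

The sphere tangent to $C$ along the circle $C\cap\{x_3=s\}$ has radius and centre
\begin{equation}\label{E:sphere}
    R_s=\cosh^2s,\qquad z_se_3,\quad\text{where }z_s=s+\sinh s\cosh s .
\end{equation}
Let $B_s$ be $C^\sigma\cap\{x_3\leq s\}$, capped by the part of this sphere in $\{x_3\geq s\}$.
It is a $C^1$ surface with one regular end, and
\[
    W(B_s)=2\pi(1+\tanh s)<4\pi .
\]
The normal of the cap points inwards precisely when $\sigma=+$.
For very negative $s$ the surface $B_s$ is an entire graph of a function $w$, with $\sup|Dw|$ and $\int|D^2w|^2$ as small as we wish.
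The graphs of $tw$, $0\leq t\leq1$, join it to $\Pi$ with energy less than $\eps$.

For large $s$ we compare $B_s$ with a resolution $B_*$ of the union of $\Pi$ and the sphere of radius $R_s$ resting on $\Pi$ at $0$.
As gluing data take the dilation by $R_s$ and constant normal paths.
Fix small $\delta$ and $1/\ell$, and let $\rho=1/R_s$; this is allowed for large $s$.
Then $B_s$ and $B_*$ share the part of $C$ within distance $\ell$ of the axis.
Their lower ends are graphs over $\{r\geq\ell\}$, and their upper sheets are graphs over $\{\ell\leq r\leq2\delta R_s\}$.
All four graphs satisfy
\[
    |Dw|\leq1,\qquad\int|D^2w|^2\leq c(\ell^{-1}+\delta^2).
\]
The remaining spherical parts differ by a vertical translation.
Interpolating linearly between the graphs, and translating the spherical part accordingly, joins $B_s$ to $B_*$.
Altogether we have a $(4\pi+\eps)$-path of surfaces of revolution from $\Pi$ to a $(4\pi+\eps)$-admissible $B_*$.

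Each surface on this path meets the axis in one point.
Add the horizontal plane through that point, oriented like the second sheet, and place a node of sign $\sigma$ there.
Flatten both ends onto $\Pi$ at a large radius, scale down, and substitute the result for the middle of the double disc.
This is an $E$-path of nodal immersions starting at $X^\sigma$, and Proposition \ref{P:lift} applies to it.

Resolving the node at the end of this path gives an $E$-admissible resolution of a pipe of sign $\sigma$ on an immersion $X'$.
Here $X'$ differs from $X$ only by a graphical bump of small energy on the second sheet.
Move the foot off the bump, scale the bump to zero, and apply Proposition \ref{P:lift} again.
Outside the handle $M$ has been altered only within discs, so the whole path respects the handle.
\end{proof}

To change the sign of a pipe we pass through the Clifford torus.
We use the theorem of Dall'Acqua, M\"uller, Sch\"atzle and Spener \cite{DMSS}: the Willmore flow of a smooth torus of revolution with $W\leq8\pi$ exists for all time, remains rotationally symmetric, and converges smoothly, up to reparametrisation, to a scaled and translated Clifford torus.

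For $0\leq\alpha\leq\pi/2$ let $Z_\alpha$ be the nodal immersion in $\R^3\cup\{\infty\}$ formed by two planes through $0$, with nodes of sign $+$ at $0$ and $\infty$.
The first plane is $\Pi$ with normal $e_3$, and the second has normal $-(\sin\alpha,0,\cos\alpha)$.
Thus $W(Z_\alpha)=8\pi$.

\begin{lemma}\label{L:clifford}
Let $\eps>0$.
\begin{enumerate}
\item Some $(8\pi+\eps)$-admissible resolution of $Z_0$ is joined to the Clifford torus by an $(8\pi+\eps)$-path of tori of revolution about the $x_3$-axis.
\item Some $(8\pi+\eps)$-admissible resolution of $Z_{\pi/2}$ is joined to the Clifford torus by an $(8\pi+\eps)$-path that carries a continuously varying simple point, starting at $e_1\in\Pi$.
The waists of the necks become parallels.
\end{enumerate}
\end{lemma}

\begin{proof}
Use coordinates $x=e^\tau(\cos\varphi\cos\theta,\cos\varphi\sin\theta,\sin\varphi)$, which identify $\R^3\setminus\{0\}$ conformally with $\R\times S^2$.
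In the product metric, a graph $\varphi=\varphi(\tau)$ that is small in $C^1$ has principal curvatures $O(|\varphi|+|\varphi''|)$.
It therefore satisfies
\begin{equation}\label{E:graph}
    \E\leq c\int\big(\varphi^2+(\varphi'')^2\big)\,d\tau .
\end{equation}

For large $s$ put $\Lambda_s^2=z_s^2-R_s^2$, with the notation of \eqref{E:sphere}.
The two spheres tangent to $C$ at heights $\pm s$ are orthogonal to $\partial B_{\Lambda_s}$.
The circles of tangency lie inside $B_{\Lambda_s}$, because
\[
    \Lambda_s^2-(\cosh^2s+s^2)=2\cosh s\,(s\sinh s-\cosh s)>0 .
\]
Continue $C\cap\{|x_3|\leq s\}$ along these spheres up to $\partial B_{\Lambda_s}$, scale by $1/\Lambda_s$, and add the image under $\tau\mapsto-\tau$.
This gives an embedded $C^1$ torus of revolution $Y_s$.
Spherical pieces do not contribute to $\E$, so
\[
    W(Y_s)=\E(Y_s)=8\pi\tanh s<8\pi .
\]
Smooth $Y_s$ near its four junction circles and apply the Willmore flow.
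By \cite{DMSS} this joins $Y_s$ to the Clifford torus through tori of revolution with $W<8\pi$.
These are embedded by the Li--Yau inequality.

Now resolve $Z_0$ symmetrically under $\tau\mapsto-\tau$, with constant normal paths and $\rho=1/\Lambda_s$.
The resolution and $Y_s$ share the piece $\rho(C\cap B_\ell)$ and its image under $\tau\mapsto-\tau$.
Each of these pieces contributes less than $4\pi$ to $\E$.
Between them, each torus consists of two graphs $\varphi^-\leq0\leq\varphi^+$.

These graphs are small in $C^1\cap W^{2,2}(d\tau)$ when $\ell$ is large, uniformly for large $s$.
Indeed, on a catenoidal end, flattened or not, $\varphi$ and its first two derivatives are $O(r^{-1}\log r)$ at catenoid radius $r\geq\ell$.
On the spherical zones $\sin\varphi=\pm(\Lambda_s/z_s)\cosh\tau$, which decays exponentially away from the junctions.
By \eqref{E:graph}, linear interpolation of the graphs joins the resolution to $Y_s$ with $W<8\pi+\eps$.
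This proves (1).

For (2), start from $Z_{\pi/2}$ and deform $\Pi$ into the graph of a small compactly supported function $\varphi_0\geq0$ with $\varphi_0(0)>0$.
Mark its point with $\tau=\theta=0$, and then decrease $\alpha$ to $0$.
The marked point stays off the second plane, since $\sin(\alpha+\varphi_0(0))>0$.
Resolve this nodal path by Proposition \ref{P:lift}, which alters it only near $0$ and $\infty$, and continue as in (1).
During the interpolation $\varphi^+(0)>0\geq\varphi^-(0)$, so the marked point remains simple.
After that the tori are embedded.
\end{proof}

\begin{proposition}[Exchanging the neck curve]\label{P:exchange}
There is an $E$-path from a parametrised $E$-admissible resolution $f$ of a pipe of sign $+$ to a parametrised $E$-admissible resolution $f'$ of a pipe of sign $-$, with the following properties.
The neck curves $a$ of $f$ and $b$ of $f'$ are dual, and the path is constant outside a one-holed torus containing $a\cup b$.
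\end{proposition}

\begin{proof}
In $S^3\subset\CC^2$ the Clifford torus is $\{|z_1|=|z_2|\}$.
The map $(z_1,z_2)\mapsto(z_2,z_1)$ lies in the connected group $SO(4)$.
It preserves this torus, reverses its normal, and exchanges meridians with parallels.

Follow the path of Lemma \ref{L:clifford}(2), and then a path in $SO(4)$ from the identity to this map.
Slide the marked point back to its previous position.
Then follow the path of Lemma \ref{L:clifford}(2) backwards, with the opposite orientation.
We obtain an $(8\pi+\eps)$-path of tori with a marked simple point, from a resolution of $Z_{\pi/2}$ to the same surface with reversed orientation.
The initial and final neck curves have intersection number $\pm1$.

Send the marked point to $\infty$ by a continuous family of M\"obius transformations.
Choose them so that the end is always horizontal with normal $e_3$, and so that at the initial and final times the first plane is mapped to $\Pi$.
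This gives a $(4\pi+\eps)$-path of tori with one regular end.

At the initial time the $x_1$-axis is mapped to the line through the two nodes.
The second plane is mapped to a sphere orthogonal to that line, so the nodes are the ends of a diameter.
The normal $-e_1$ of the second plane points away from the side containing the marked point.
The sphere is therefore oriented inwards, and we have a resolved pipe of sign $+$ on $\Pi$.
At the final time the orientation of the sphere and both signs are reversed, and we have a resolved pipe of sign $-$.

Flatten the end, scale down, and substitute the result for the middle of one sheet of the double disc.
For small $\eps$ this is the required path.
The curves $a$ and $b$ lie in a one-holed torus and have intersection number $\pm1$, so after an isotopy they cross once.
\end{proof}

\section{Generation of the spin mapping class group}\label{S:group}

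For dual curves $a,b$ put
\[
    S_{a,b}:=T_aT_bT_a=T_bT_aT_b .
\]
This class exchanges $a$ and $b$, and is supported in a regular neighbourhood of $a\cup b$.
Hence it preserves $q$, and $\Psi(S_{a,b})=1$.
Its square fixes $a$ and induces a map of $\Sigma_a$ supported in a disc, so $S_{a,b}^2\in K_a$.

\begin{lemma}\label{L:transitive}
The group $K_a$ acts transitively on the curves dual to $a$.
\end{lemma}

\begin{proof}
Two curves $b,b'$ dual to $a$ determine embedded arcs in $\Sigma_a$ joining the two caps.
Any two embedded arcs in a connected surface are ambient isotopic.
So there is an orientation preserving class $k$ that fixes $a$ and is trivial on $\Sigma_a$, and which, after composition with a power of $T_a$, satisfies $k(b)=b'$.

The function $q\circ k_*-q$ is linear and vanishes on $b$.
If $x\cdot a=0$, then $k_*x\in\{x,x+a\}$ and $q(x+a)=q(x)$, so the function also vanishes on $x$.
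These classes span $H_1(\Sigma;\Z_2)$, and therefore $k\in K_a$.
\end{proof}

\begin{theorem}\label{T:generation}
Suppose that $q$ has Arf invariant zero.
Let $a,b$ be dual, and let $N$ be the group generated by $K_a$ and $K_b$.
Then $\Gamma^+=N\cup NS_{a,b}$.
\end{theorem}

\begin{proof}
The class $S_{a,b}$ normalises $N$ and its square lies in $N$.
If $g=1$, then $\Gamma^+$ is the theta subgroup of $SL_2(\Z)$.
This is generated by $T_a^2$ and $S_{a,b}$, and the claim follows.

Let $g\geq2$.
We use the following system of untwisted curves from \cite{Hirose}.
There is a chain $c_1,\dots,c_{2g+1}$, in which consecutive curves are dual and all other pairs are disjoint.
For $2\leq j\leq g-1$ there is a curve $b_{2j}$, dual to $c_{2j}$ and disjoint from the rest of the system.
With $b_2=c_1$ and $b_{2g}=c_{2g+1}$, the curves $b_{2j},c_{2j+1},b_{2j+2}$ bound a pair of pants for $1\leq j\leq g-1$.

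Hirose proves \cite[Theorem 3.1]{Hirose} that $\Gamma^+$ is generated by
\begin{enumerate}
\item[(i)] classes $T_cT_{c'}T_c^{-1}$, with $c,c'$ dual curves of the system;
\item[(ii)] squares $T_c^2$, with $c$ in the system;
\item[(iii)] $T_{c_1}T_{c_3}T_{b_4}$ and, if $g\geq3$, $T_{b_4}T_{c_5}T_{c_7}\cdots T_{c_{2g+1}}$.
\end{enumerate}
In view of (ii), we may replace (iii) by the products $T_{b_{2j}}T_{c_{2j+1}}T_{b_{2j+2}}$, $1\leq j\leq g-1$, which also preserve $q$.

We may arrange that $(c_1,c_2)=(a,b)$.
Indeed, the restriction of $q$ to the complement of any dual pair has Arf invariant zero.
Any two such forms on a one-holed surface are related by a diffeomorphism fixing the boundary.

We first show that $N$ is normal.
Let $\mathcal N$ be its normaliser in $\Gamma^+$; all stabilisers are taken in $\Gamma^+$.
The group $\Stab(a)\cap\Stab(b)$ normalises both $K_a$ and $K_b$.
By Lemma \ref{L:transitive},
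\[
    \Stab(a)=K_a\cdot\big(\Stab(a)\cap\Stab(b)\big)\subset\mathcal N .
\]
Since $S_{a,b}\in\mathcal N$, the same lemma shows that the orbit $\mathcal N a$ contains every curve dual to $a$.
By conjugation, for each $c\in\mathcal Na$ we have $\Stab(c)\subset\mathcal N$ and $K_c\subset N$, and every curve dual to $c$ lies in $\mathcal Na$.
The whole system is therefore contained in $\mathcal Na$.

Each generator of type (i) fixes $c_1$ or $c_5$, and each of the others fixes the curves about which it twists.
Hence $\mathcal N=\Gamma^+$.

It remains to compute $\Gamma^+/N$.
The squares (ii) lie in $N$.
Suppose that $c,c',c''$ bound one of the pairs of pants above.
Then $c'$ and $c''$ are isotopic in $\Sigma_c$, so $T_cT_{c'}T_{c''}^{-1}\in K_c$, and $T_cT_{c'}T_{c''}\in N$.
A generator of type (i) equals $S_{c,c'}T_c^{-2}$.
If $c'$ and $c''$ are both dual to $c$, then by Lemma \ref{L:transitive} the classes $S_{c,c'}$ and $S_{c,c''}$ are conjugate under $K_c$, and so they agree modulo $N$.
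The system is connected by dual pairs and $S_{c,c'}=S_{c',c}$.
Every generator of type (i) is therefore congruent to $S_{a,b}$ modulo $N$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:main}

Take two copies of the unit sphere with opposite orientations, and $g+1$ equally spaced points on the equator.
For $\boldsymbol\sigma=(\sigma_0,\dots,\sigma_g)$, let $Q(\boldsymbol\sigma)$ be the nodal immersion with a node of sign $\sigma_j$ joining the two copies at the $j$-th point.
It has energy $8\pi$, and its resolutions have genus $g$.

For $g\geq2$ fix a $9\pi$-admissible resolution of $Q(+,\dots,+)$, using Euclidean charts with radial $x_3$-axis and constant normal paths.
Its two sheets coincide away from the necks.
Near the necks they are graphs $\pm w$ with $w\geq0$, and their normals point away from each other.
A nearby parallel surface in the direction of the normal is therefore embedded, and it bounds a thickened sphere with $g+1$ holes.
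This is $f_g$.
It is unknotted, and it is symmetric under reflection in the equatorial plane.

For every $g\geq1$, the surface $f_g$ is joined by a $9\pi$-path to a $9\pi$-admissible resolution of $Q(+,\dots,+)$, after a suitable choice of orientation on $\Sigma$.
For $g\geq2$ this holds by construction.
For $g=1$ it follows from Lemma \ref{L:clifford}(1).
Indeed, $Z_0$ is carried to $Q(+,+)$ by a M\"obius transformation whose pole lies on the $x_3$-axis.
This transformation can be joined to the identity while keeping the pole on the extended axis, which the resolution does not meet.

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $E>12\pi$, and choose $\eps>0$ small compared with $E-12\pi$.
Given $\boldsymbol\sigma$ and an index $j$, flatten both spheres slightly near the $j$-th node.
Resolve the other $g$ nodes $(8\pi+\eps)$-admissibly, and forget the $j$-th node.
Since $g\geq1$, the result is a connected immersed surface $X$ of genus $g-1$.
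It has a double disc and satisfies $W(X)<8\pi+\eps$, so Section \ref{S:pipes} applies to it.
By Proposition \ref{P:lift}, the $E$-admissible resolutions of $X^{\sigma_j}$ and of $Q(\boldsymbol\sigma)$ are joined by $E$-paths.

We first produce an eversion.
Propositions \ref{P:transfer} and \ref{P:exchange} give $E$-paths between resolutions of
\[
    X^+,\qquad P^+,\qquad P^-,\qquad X^-,
\]
in this order.
So the sign $\sigma_j$ can be changed along an $E$-path.
Doing this for $j=0,\dots,g$ joins the resolutions of $Q(+,\dots,+)$ to those of $Q(-,\dots,-)$.
The latter nodal immersion is the former with its orientation reversed.
Therefore
\begin{equation}\label{E:reversing}
    G_E(f_g)\text{ contains an orientation reversing class.}
\end{equation}

Now take $\boldsymbol\sigma=(+,\dots,+)$ and $j=0$.
Let $f,f',a,b$ be as in Proposition \ref{P:exchange}, parametrised so that they are joined to $f_g$ by $E$-paths.
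Proposition \ref{P:feet}, applied to $f$ and to $f'$, gives
\[
    N=\langle K_a,K_b\rangle\subset G_E(f_g).
\]
Suppose that $E<16\pi$.
Then $G_E(f_g)\subset\ker\Psi$ by \eqref{E:lower}.
Since $\Psi(S_{a,b})=1$, Theorem \ref{T:generation} shows that $N=\Gamma^+\cap\ker\Psi$.
Together with \eqref{E:reversing} this yields
\begin{equation}\label{E:even}
    G_E(f_g)=\ker\Psi\qquad\text{for }12\pi<E<16\pi .
\end{equation}
Hence $\beta(f_g,h)\leq12\pi$ whenever $\Psi(h)=0$.

Finally let $E>16\pi$.
Construct $X,f,f'$ as above, with $\eps$ small compared with $E-16\pi$.
Insert the cylinders of Theorem \ref{T:reversal} at the centre of the double disc of $X$, with continuously varying gluing data.
By Lemma \ref{L:insert}, this joins a resolution of $X^-$ to a resolution of $X^+$ with energy at most
\[
    W(X)+8\pi+\eps+O(\delta)<E .
\]
This path respects the handle.
Applying Proposition \ref{P:transfer} before and after it, we obtain an $E$-path from $f'$ to $f\circ h$, for some $h$, that respects the handle.

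Thus $h\in G_E(f_g)\cap\Gamma^+$ and $h(b)=a$, and the induced map $\Sigma_b\to\Sigma_a$ is compatible with the identifications of both surfaces with $M$.
The map $\Sigma_a\to\Sigma_b$ induced by $S_{a,b}$ is also compatible with them, because $f$ and $f'$ agree outside a one-holed torus that supports $S_{a,b}$.
Hence $hS_{a,b}\in K_a\subset G_E(f_g)$, and so $S_{a,b}\in G_E(f_g)$.
This class has odd parity.
By \eqref{E:even} we conclude that $G_E(f_g)=\Gamma$ for every $E>16\pi$.
With \eqref{E:lower}, this gives $\beta(f_g,h)=16\pi$ whenever $\Psi(h)=1$.
The statement about components follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:eversions}]
The map $(\theta,\phi)\mapsto(\phi,\theta)$ exchanges two dual curves.
It therefore preserves $q$, and its parity is $1+2\equiv1$.
This proves (1).

For (2), all reflections of $\R^3$ are joined through isometries, so we may use the reflection in the equatorial plane.
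It acts on $f_g$ by an orientation reversing diffeomorphism $h$.
The group $H_1(\Sigma;\Z_2)$ is spanned by curves that $h$ preserves: a meridian and the outer equator if $g=1$, and the waists of the necks together with the fixed curves if $g\geq2$.
So $h_*=\mathrm{Id}$, $h\in\Gamma$ and $\Psi(h)\equiv g+1$.

Statement (3) follows from \eqref{E:reversing} and \eqref{E:even}.
\end{proof}

\section{Appendix: Calculations for the Enneper Potential}

\begin{proof}[Proof of Lemma \ref{L:enneper}]
Put $\varrho=r^2$ and $L=\varrho\,\partial_\varrho+\frac i2\partial_\theta$, so that $\db=\bar z^{-1}L$.
Write
\[
    \psi_*=(u,v)=\big(n/d,\ \sqrt3\,\bar z\,k/d\big),\qquad n=\varrho(m+c^2-ics),\qquad k=c+ism .
\]
Then
\[
    Ld=\varrho(2m-c^2+2ics),\qquad Ln=\varrho(2\varrho+3c^2-3ics),\qquad k+Lk=\varrho(-c+2is).
\]
Multiplying out with $c^2+s^2=1$ gives
\[
    d\,Ln-n\,Ld=3\varrho mc\,\bar k,\qquad d\,(k+Lk)-k\,Ld=-mc\,\bar n .
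\]
These are the equations $\db u=U\bar v$ and $\db v=-U\bar u$.
The bounds on $U$ and $\psi_*$ follow from the formulae, since $d\geq\frac34m^2$.

For the energy, substitute $y=(\varrho-1)/(\varrho+1)$ and use
\[
    \int_0^{2\pi}\frac{c^2\,d\theta}{(1-\lambda c^2)^2}=\pi(1-\lambda)^{-3/2},\qquad0\leq\lambda<1 .
\]
This gives
\[
    4\int_\CC U^2
    =3\int_{-1}^1\int_0^{2\pi}\frac{c^2\,d\theta\,dy}{\big(1-\frac14(1-y^2)c^2\big)^2}
    =24\pi\int_{-1}^1\frac{dy}{(3+y^2)^{3/2}}
    =8\pi .
\]
The rotation $\theta\mapsto\theta+\pi/2$ changes the sign of $U$, so $U_+$ and $U_-$ contribute equally.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar}
C. B\"ar, \emph{Lower eigenvalue estimates for Dirac operators}, Math. Ann. \textbf{293} (1992), 39--46.

\bibitem{DMSS}
A. Dall'Acqua, M. M\"uller, R. Sch\"atzle and A. Spener, \emph{The Willmore flow of tori of revolution}, Anal. PDE \textbf{17} (2024).

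\bibitem{FM}
B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FSK}
G. Francis, J. M. Sullivan, R. B. Kusner, K. A. Brakke, C. Hartman and G. Chappell, \emph{The minimax sphere eversion}, in Visualization and Mathematics, Springer, 1997, 3--20.

\bibitem{Hirose}
S. Hirose, \emph{On diffeomorphisms over surfaces trivially embedded in the 4-sphere}, Algebr. Geom. Topol. \textbf{2} (2002), 791--824.

\bibitem{Kato}
T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{Konopelchenko}
B. G. Konopelchenko, \emph{Induced surfaces and their integrable dynamics}, Stud. Appl. Math. \textbf{96} (1996), 9--51.

\bibitem{KP}
W. K\"uhnel and U. Pinkall, \emph{On total mean curvatures}, Quart. J. Math. Oxford \textbf{37} (1986), 437--447.

\bibitem{Kusner}
R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. \textbf{138} (1989), 317--345.

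\bibitem{KS}
E. Kuwert and R. Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. \textbf{160} (2004), 315--357.

\bibitem{LiYau}
P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{MBS}
E. M\"ader-Baumdicker and J. Seidel, \emph{The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow}, arXiv:2506.23359.

\bibitem{MN}
F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. \textbf{179} (2014), 683--782.

\bibitem{MaxBanchoff}
N. Max and T. Banchoff, \emph{Every sphere eversion has a quadruple point}, in Contributions to Analysis and Geometry, Johns Hopkins University Press, 1981, 191--209.

\bibitem{MS}
D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

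\bibitem{Nowik}
T. Nowik, \emph{Automorphisms and embeddings of surfaces and quadruple points of regular homotopies}, J. Differential Geom. (2001), 421--455; see also arXiv:math/9909020, Theorem 5.7.

\bibitem{Pinkall}
U. Pinkall, \emph{Regular homotopy classes of immersed surfaces}, Topology \textbf{24} (1985), 421--434.

\bibitem{Riviere}
T. Rivi\`ere, \emph{Willmore minmax surfaces and the cost of the sphere eversion}, J. Eur. Math. Soc. \textbf{23} (2021), 349--423.

\bibitem{Smale}
S. Smale, \emph{A classification of immersions of the two-sphere}, Trans. Amer. Math. Soc. \textbf{90} (1959), 281--290.

\bibitem{Taimanov}
I. A. Taimanov, \emph{Two-dimensional Dirac operator and the theory of surfaces}, Russian Math. Surveys \textbf{61} (2006), 79--159.

\bibitem{TaimanovEnneper}
I. A. Taimanov, \emph{Blowing up solutions of the modified Novikov--Veselov equation and minimal surfaces}, Theoret. and Math. Phys. \textbf{182} (2015), 173--181.

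\bibitem{Waldhausen}
F. Waldhausen, \emph{Heegaard-Zerlegungen der 3-Sph\"are}, Topology \textbf{7} (1968), 195--203.

\bibitem{Wojtowytsch}
S. Wojtowytsch, \emph{Helfrich's energy and constrained minimisation}, arXiv:1608.02823.

\end{thebibliography}

\end{document}
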